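\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{subsubsection}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{setup}[subsubsection]{Setup}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ss}{\mathscr S}
\newcommand{\Sig}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
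\newcommand{\fn}{\mathfrak n}
\newcommand{\hsc}{\mathfrak h^{\mathrm{sc}}}
\newcommand{\Et}{\mathbf{Et}_{K,p}}
\newcommand{\BT}{\mathrm{BT}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Purity for integral canonical models]{Purity and the pointwise mapping property for integral canonical models of every type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Madapusi and Youcis showed that, for $p>3$, a pointwise crystalline map from the generic fiber of a smooth scheme to a Shimura variety extends to the integral canonical model. We prove this at every prime and for Shimura data of every type, and we allow all regular schemes satisfying the condition under which Vasiu and Zink extend abelian schemes. For smooth schemes over a base of ramification index $e$, the property holds when $e$ is less than an explicit power of $p$. Outside one family of type $A$, it fails for all other $e$; in particular the range is exact for the exceptional Shimura varieties. The local inputs are a purity theorem for apertures, and a criterion, valid for all reductive groups and all Hodge--Tate weights, for a crystalline local system to come from a locally free prismatic $F$-crystal.
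\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An integral canonical model is determined by the maps that it receives. Madapusi--Youcis prove that a map from the generic fiber of a normal, flat, excellent scheme extends to the model exactly when the $p$-adic local system that it classifies comes from an aperture \cite[Theorem 1]{MY}. For smooth schemes and $p>3$, they show that a condition on points already supplies the aperture \cite[Theorem 2]{MY}. This article removes the restriction on $p$, passes from smooth to regular schemes, and locates the point at which the statement stops being true. No moduli interpretation is used.

\subsection{The pointwise mapping property}

\begin{setup}
Let $(G,\cG,X,K)$ be a neat Shimura tuple that is unramified at $p$, so that $\cG$ is a reductive model of $G$ over $\Z_p$ and $K=\cG(\Z_p)K^p$. Let $v\mid p$ be a place of the reflex field $\mathsf E$, and put $\cO=\cO_{\mathsf E,(v)}$. The Shimura variety $\Sh_K$ carries a $\cG^c(\Z_p)$-local system $\Et$. We fix an \textbf{integral canonical model} (\textbf{ICM}) $\Ss_K$ in the sense of \cite[Definition 6.5.2]{MY}. This is a separated algebraic space of finite type over $\cO$, with generic fiber $\Sh_K$ and two properties. First, $\Et$ comes from a formally \'etale map $\varpi\colon\widehat\Ss_K\to\BT^{\cG^c,-\mu_v}_\infty$ to the stack of apertures of \cite{GM}. Second, a point of $\Sh_K$ over a complete discretely valued extension of $\mathsf E_v$ with perfect residue field is integral if and only if $\Et$ is crystalline there, if and only if it is potentially crystalline there.
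\end{setup}

\begin{definition}[The threshold]
Let $\cG$ be reductive over $\Z_p$, and let $\lambda$ be a cocharacter of $\cG$ over $W=W(\overline{\mathbb F}_p)$. Write $\cG^{\ad}_W=\prod_{i\in I}H_i$ with $H_i$ simple; Frobenius $\sigma$ permutes $I$. Let $I_\lambda$ be the set of $i$ such that $\lambda$ is non-trivial in $H_i$. We put
\[
q(\cG,\lambda)=p^g,\qquad g=\min\{n\geq1:\ \sigma^nI_\lambda\cap I_\lambda\neq\emptyset\},
\]
and $q(\cG,\lambda)=\infty$ if $I_\lambda$ is empty. For a Shimura tuple we put $q=q(\cG,\mu_v)$. Thus $q\geq p$, with equality if $G^{\ad}$ is absolutely simple.
\end{definition}

\begin{definition}[Mild rings]\label{def:mild}
Let $(R,\fm_R)$ be a regular local ring of mixed characteristic $(0,p)$, with regular parameters $x_1,\dots,x_d$ and residue field $\kappa$. Write $\widehat R/p=\kappa[[x_1,\dots,x_d]]/(f)$. We call $R$ \textbf{$q$-mild} if at least one of the following holds:
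\begin{enumerate}
\item[(a)] $p\notin\fm_R^q$;
\item[(b)] $f\notin(x_1^p,\dots,x_d^p)+(x_1,\dots,x_d)^{2p-2}$.
\end{enumerate}
\end{definition}

\begin{introthm}[Pointwise mapping property, \S\ref{sec:global}]\label{thm:main}
Let $p$ be any prime and $\Ss_K$ an ICM of any type. Let $\cX$ be a regular flat $\cO$-scheme whose local rings of residue characteristic $p$ and dimension at least $2$ are $q$-mild. For a map $\psi\colon\cX_\eta\to\Sh_K$, the following are equivalent:
\begin{enumerate}
\item $\psi$ extends to $\cX\to\Ss_K$.
\item The local ring of $\cX$ at each generic point of its special fiber is dominated by a complete discrete valuation ring $V$ with perfect residue field, such that $\psi^*\Et$ is potentially crystalline over $V[1/p]$.
\end{enumerate}
If $\cX$ is locally of finite type over $\cO$ or $\cO_{\mathsf E_v}$, they are also equivalent to:
\begin{enumerate}
\item[(3)] $\psi$ is \textbf{pointwise crystalline}: $\psi^*\Et$ is crystalline at every point of $\cX(\cO_F)$, for every finite $F/\mathsf E_v$.
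\end{enumerate}
In particular, if $\Ss_K$ is proper, then every map $\cX_\eta\to\Sh_K$ extends.
\end{introthm}

We say that a $\Z_p$-simple factor of $\cG^{\ad}$ has \textbf{rank one} if the cocharacter is non-trivial in exactly one of its geometric factors, and that pair is isomorphic to $(\mathrm{PGL}_n,(1,0,\dots,0))$.

\begin{introthm}[The exact range of ramification, \S\ref{sec:sharp}]\label{thm:sharp}
Let $F/\mathsf E_v$ be finite, of ramification index $e$. Consider the statement:
\begin{itemize}
\item[$(\ast)$] for every smooth $\cO_F$-scheme $\cX$, every pointwise crystalline map $\cX_\eta\to\Sh_K$ extends to $\cX\to\Ss_K$.
\end{itemize}
If $e<q$, then $(\ast)$ holds. Suppose that the minimum defining $q$ is attained on a factor that is not of rank one, and that $\varpi$ is surjective on $\overline{\mathbb F}_p$-points. Then $(\ast)$ holds if and only if $e<q$.
\end{introthm}

\begin{remark}
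The hypothesis on the factor is automatic outside type $A$. The map $\varpi$ is surjective for all the ICMs constructed in \cite{MY}, including the exceptional ones; see Theorems 8 and 8.1.1 there. For example, for these models and $G^{\ad}$ absolutely simple of type $E_6$ or $E_7$, statement $(\ast)$ holds exactly when $e\leq p-1$.
\end{remark}

\subsection{Local results}

Theorem~\ref{thm:main} follows from the mapping property of \cite{MY} and the next result.

\begin{introthm}[Purity for apertures, \S\ref{sub:purity}]\label{thm:purity}
Let $\cG$ be reductive over $\Z_p$, and let $\mu$ be a minuscule cocharacter over an unramified ring of integers $\hat\cO$. Let $R$ be a $q(\cG,\mu)$-mild $\hat\cO$-algebra of dimension $2$, with punctured spectrum $U_R$. Then restriction
\[
\BT^{\cG,\mu,\alg}_\infty(R)\to\BT^{\cG,\mu,\alg}_\infty(U_R)
\]
is an equivalence.
\end{introthm}

Part of the method does not need the cocharacter to be minuscule.

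\begin{introthm}[Local freeness, \S\ref{sub:cris}]\label{thm:cris}
Let $L$ be a complete discretely valued field of mixed characteristic $(0,p)$, with perfect residue field and ramification index $e$. Let $\mathfrak X$ be a smooth formal $\cO_L$-scheme, or the formal spectrum of $\cO_L[[t_1,\dots,t_n]]$. Let $\cG$ be reductive over $\Z_p$, and let $\mathsf Q$ be a crystalline $\cG(\Z_p)$-local system of type $\lambda$ on $\mathfrak X_\eta$. If
\[
e\cdot\max_{\alpha\text{ a root}}\langle\alpha,\lambda\rangle<q(\cG,\lambda),
\]
then in every representation of $\cG$ the local system $\mathsf Q$ comes from a locally free prismatic $F$-crystal. In particular, for $\mu$ minuscule and $e\leq p-1$, the \'etale realization is an equivalence
\[
\BT^{\cG,\mu}_\infty(\mathfrak X)\simeq\mathrm{Loc}^{\mathrm{crys},\mu}_{\cG(\Z_p)}(\mathfrak X_\eta).
\]
\end{introthm}

\subsection{Comparison with existing results}

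\begin{remark}[Comparison with Madapusi--Youcis and Liu--Moon]
The last assertion of Theorem~\ref{thm:cris} is \cite[Theorem 5.1.4]{MY} when $2e<p-1$. That proof applies to the adjoint representation an argument of Liu--Moon \cite{LM}, which needs $er<p-1$ for weights in an interval of length $r$. This is the origin of the hypothesis $p>3$ in \cite[Theorem 2]{MY}; for pre-abelian data it is relaxed to $p>2$ in Proposition 8.3.2 there. Exceptional models are constructed in \cite{BST,MY} for large $p$. At those primes, Theorem~\ref{thm:main} doubles the range of ramification accessible by that method and allows singular special fibers.
\end{remark}

\begin{remark}[Comparison with Vasiu--Zink and Gabber--Vasiu]
Condition (b) is the one under which Vasiu--Zink \cite[Theorem 3]{VZ} extend abelian schemes and Gabber--Vasiu \cite[Theorem 1]{GV} extend $p$-divisible groups. For data of Hodge type, the case (b) of Theorem~\ref{thm:main} therefore follows from \cite{VZ}. It is announced in \cite[\S1]{GV} that (b) is also necessary for $p$-divisible groups over henselian rings of dimension $2$.

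Three ideas below come from this circle: comparing a module of finite length with its Frobenius pullback, passing from dimension $2$ to higher dimensions by hyperplane sections, and producing counterexamples by an isogeny, as Raynaud and Gabber did. The arguments in those papers need a representation with two weights, and $E_6$ and $E_7$ have none. We replace it by an inequality for the adjoint action (Lemma~\ref{lem:norm}), which suffices in case (a). Case (b) also needs a rigidity statement modulo $p^2$ (Proposition~\ref{prop:rigid}). Its proof uses a logarithmic derivative in the direction of $p$, which plays the role of a Sen operator.
\end{remark}

\begin{remark}[What is left open]
We do not determine the exact range in Theorem~\ref{thm:sharp} when $q$ is attained only on factors of rank one. Nor do we classify all the regular schemes for which Theorem~\ref{thm:main} holds: in dimension at least $3$, our hypothesis only records what can be seen on a surface.
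\end{remark}

\subsection{Notation, conventions and quoted results}\label{sub:quoted}

An object of $\BT^{\cG,\mu,\alg}_n(R)$ consists of an $n$-truncated aperture over the $p$-adic completion $R^\wedge$, a $\cG(\Z/p^n)$-local system on $R[1/p]$, and an identification of the latter with the \'etale realization over $R^\wedge[1/p]$. We use the following results.
\begin{enumerate}
\item[(F1)] For finite $n$, $\BT^{\cG,\mu,\alg}_n$ is an Artin stack with affine diagonal \cite[Theorem 4.1.3]{MY}. Its map to the corresponding stack for $\cG^{\ad}$ is a gerbe under a finite constant group, followed by a torsor under a finite constant group \cite[Proposition 5.4.8]{MY}.
\item[(F2)] If $\cX$ is normal, flat and excellent, then $\psi\colon\cX_\eta\to\Sh_K$ extends if and only if $\psi^*\Et$ lifts to $\BT^{\cG^c,-\mu_v,\alg}_\infty(\cX)$ \cite[Theorem 6.5.4]{MY}.
\item[(F3)] Let $(A,(E))$ be a $p$-torsion free prism. An aperture over $A/E$ gives a \textbf{window}: a $\cG$-torsor $P$ over $A$ with an isomorphism $\Phi\colon\varphi^*P[1/E]\to P[1/E]$ that is, locally for the completely \'etale topology, of the form $g_1\mu(E)g_2$ with $g_1,g_2$ integral. For perfect prisms this is an equivalence \cite[3.2.13, 3.2.17, 3.2.18]{MY}. The sign of $\mu$ here is a convention that affects none of our statements.
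\item[(F4)] Local systems on the generic fiber are equivalent to Laurent $F$-crystals \cite[Corollary 3.8]{BS}. The value on $(A,(E))$ of the \'etale realization of an aperture is the $p$-adic completion of $(P[1/E],\Phi)$ \cite[Construction 3.8.1]{MY}.
\item[(F5)] For $\mathfrak X$ as in Theorem~\ref{thm:cris}, crystalline local systems are equivalent to analytic prismatic $F$-crystals \cite{DLMS,GR}. Such a crystal is locally free if and only if, for each complete local ring at a closed point, the reflexive hull of its value on a Breuil--Kisin prism is free. A $\cG(\Z_p)$-local system of minuscule type $\mu$ comes from an aperture if and only if this holds in a faithful representation \cite[5.1.8, 5.1.9, 5.1.11]{MY}.
\end{enumerate}

\section{Torsors with Frobenius on a punctured surface}

This section contains the main argument, which involves only torsors over power series rings.

\subsection{Obstruction classes}

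\begin{setup}\label{setup:S}
Let $k$ be algebraically closed of characteristic $p$. Put $W=W(k)$, $S=W[[x,y]]$ and $S_n=S/p^n$, and let $\varphi$ be the Frobenius lift with $\varphi(x)=x^p$ and $\varphi(y)=y^p$. Fix $E\in S$ with $E\equiv p\bmod(x,y)$, whose image $f\in S_1$ is non-zero. Let $\fm$ be the maximal ideal of $S_1$, and $e$ the $\fm$-adic order of $f$.

The punctured spectrum $U_n$ of $S_n$ has $H^0(U_n,\cO)=S_n$. Every element of
\[
\mathsf I=H^1(U_1,\cO)=S_1[1/xy]/(S_1[1/x]+S_1[1/y])
\]
is killed by a power of $\fm$. The socle of $\mathsf I$ is spanned by $[1/xy]$, and $[1/(xy)^Q]$ has annihilator $(x^Q,y^Q)$.

Let $H$ be a split simple adjoint group over $W$, with maximal torus $T$, simple roots $\alpha_1,\dots,\alpha_\ell$ and highest root $\theta$. Put $\fh=\Lie H$, and let $\hsc$ be the Lie algebra of the simply connected cover. Unless they are applied to an element of $\fh$, the operators $\Ad$ and $\ad$ act on $\hsc$. For Chevalley root vectors $e_\beta$, the element $h_\beta=[e_\beta,e_{-\beta}]\in\hsc$ is non-zero modulo $p$, for every $p$.
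\end{setup}

\begin{definition}
A \textbf{modification} $\Phi\colon P'\dashrightarrow P$ of $H$-torsors on $U_n$ is an isomorphism over $S_n[1/E]$. It has \textbf{height at most $h$} if $E^h\Ad\Phi$ is regular on $U_n$. It has \textbf{type $\mu$} if it has the form $g_1\mu(E)g_2$, with $g_1,g_2$ regular, on an fpqc cover of $U_n$. If $\mu$ is minuscule, this implies height at most $1$.
\end{definition}

\begin{construction}\label{con:c}
Let $\Phi\colon P'\dashrightarrow P$ be a modification on $U_{n+1}$, with $n\geq1$, and suppose that $P$ and $P'$ are trivialized over $U_n$. Lift the trivializations over the affine opens $D(x)$ and $D(y)$. The transition functions are $1+p^nc$ and $1+p^nc'$, and the two matrices of $\Phi$ satisfy
\begin{equation}\label{eq:cech}
\Phi_y=(1-p^nc)\,\Phi_x\,(1+p^nc').
\end{equation}
The classes $c,c'\in\fh\otimes\mathsf I$ are the obstructions to lifting the trivializations to $U_{n+1}$. Write $\bar\Phi\in H(S_1[1/f])$ for the reduction of $\Phi$.

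If $\Phi$ has height at most $h$, then $A=f^h\Ad\bar\Phi$ has entries in $S_1$, and
\begin{equation}\label{eq:linear}
A\circ\ad c'=\ad c\circ A\quad\text{in }\End(\hsc)\otimes\mathsf I.
\end{equation}
Indeed, $E^h\Ad\Phi_x$ and $E^h\Ad\Phi_y$ are regular on $D(x)$ and $D(y)$ and agree modulo $p^n$. Both are therefore congruent modulo $p^n$ to one matrix over $S_{n+1}$, and their difference is $p^n$ times a coboundary. By \eqref{eq:cech}, this difference is $p^n(A\circ\ad c'-\ad c\circ A)$.
\end{construction}

\subsection{An inequality for the adjoint action}

Solving \eqref{eq:linear} for $c'$ by multiplying with $f^h\Ad\bar\Phi^{-1}$ would cost a factor $f^{2h}$. The next lemma shows that, as far as valuations are concerned, the cost is only $f^h$.

\begin{lemma}\label{lem:norm}
Let $V$ be a discrete valuation ring over $W$. Let $\gamma\in H(\operatorname{Frac}V)$, and let $X\in\fh\otimes V$ be non-zero modulo the maximal ideal. Then some entry of $\Ad\gamma\circ\ad X$ has valuation at most $0$.
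\end{lemma}

\begin{proof}
We may assume that $V$ is complete, with uniformizer $\pi$. By the Cartan decomposition we may assume, after conjugating $X$ by an element of $H(V)$, that $\gamma=\nu(\pi)$ with $\nu\in X_*(T)$. Write $X=X_0+\sum X_\beta e_\beta$ with $X_0\in\Lie T$.

The toral component of $\Ad\gamma\,[X,e_{-\beta}]$ is $X_\beta h_\beta$. This proves the lemma if some $X_\beta$ is a unit. Otherwise $X_0$ is non-zero modulo $\pi$. As $H$ is adjoint, $d\beta(X_0)$ is a unit for some root $\beta$, and after changing the sign of $\beta$ we have $\langle\beta,\nu\rangle\leq0$. The $e_\beta$-component of $\Ad\gamma\,[X,e_\beta]$ is $\pi^{\langle\beta,\nu\rangle}d\beta(X_0)$.
\end{proof}

\begin{remark}\label{rem:height0}
Taking $\gamma=1$ shows that $\ad$ is injective modulo $p$. Hence $\Ad\colon H\to\GL(\hsc)$ has trivial kernel and is a closed immersion. It has determinant $1$, so a modification of height $0$ is an isomorphism. In that case $\bar\Phi\in H(S_1)$, and \eqref{eq:linear} reads $c=\Ad(\bar\Phi)c'$.
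\end{remark}

\subsection{Minuscule modifications}

This subsection sharpens Lemma~\ref{lem:norm} from valuations to ideals. Let $\mu\neq0$ be dominant and minuscule. Let $\fn^-\subset\hsc$ be the sum of the root spaces with $\langle\beta,\mu\rangle=-1$, and let $P^-$ be the parabolic subgroup with these roots in its unipotent radical. It is the scheme-theoretic stabilizer of $\fn^-$, because the $h_\beta$ are non-zero modulo $p$.

\begin{lemma}\label{lem:type}
Let $\Lambda$ be $S$ or $S_1$, and let $\Phi\in H(\Lambda[1/E])$. Suppose that, after a faithfully flat extension of the local ring at each generic point of $V(E)$, we can write $\Phi=g_1\mu(E)g_2$ with $g_1,g_2$ integral. If $A=E\Ad\Phi$ has rank $\dim\fn^-$ at the closed point, then $\Phi\in H(\Lambda)\mu(E)H(\Lambda)$.
\end{lemma}

\begin{proof}
The cokernel of $A$ modulo $E$ is generated by $\dim\fh-\dim\fn^-$ elements, and is free of that rank at the associated points of $\Lambda/E$. It is therefore free, and the image of $A$ modulo $E$ is a direct summand. The resulting point of the Grassmannian of $\hsc$ lies in the closed subscheme $H/P^-$ at the associated points, hence everywhere. So the image is $g\fn^-$ for some $g\in H(\Lambda)$.

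At a generic point of $V(E)$ we get $g^{-1}g_1\in P^-$ modulo $E$, so that $\mu(E)^{-1}g^{-1}g_1\mu(E)$ is integral. Thus $\mu(E)^{-1}g^{-1}\Phi$ is integral in codimension one, and lies in $H(\Lambda)$.
\end{proof}

\begin{remark}[The wonderful compactification]\label{rem:wonderful}
Let $\overline H$ be the wonderful compactification of $H$, which is smooth and projective over $W$ \cite{DCP,Str,Li}. Embed $T$ in $\mathbb A^\ell$ by the coordinates $t_j=\alpha_j(t)$. The translates of the big cell cover $\overline H$, so $(g_1,t,g_2)\mapsto g_1tg_2$ extends to a smooth surjection $H\times\mathbb A^\ell\times H\to\overline H$. The polar divisor $\Delta$ of $\Ad$ pulls back to $\theta(t)=0$. The Maurer--Cartan form $\omega=g^{-1}dg$ pulls back to
\[
\Ad(g_2^{-1})\bigl(\Ad(t^{-1})\,g_1^{-1}dg_1+t^{-1}dt\bigr)+g_2^{-1}dg_2 .
\]
Every positive root, as a monomial in the $t_j$, divides $\theta(t)$. So the poles of $\omega$ are bounded by $\Delta$.

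We use this as follows. Let $\Psi,\Psi'$ be maps from a flat $\Z/p^{n+1}$-scheme to $\overline H$ that agree modulo $p^n$, and suppose that $\Delta$ pulls back to a Cartier divisor $D$ on the special fiber. The two maps differ by a tangent vector. Evaluating $\omega$ on it gives
\begin{equation}\label{eq:MC}
\Psi'=\Psi\cdot(1+p^nX)\quad\text{with }X\in\fh\otimes\cO(D).
\end{equation}
Note also that a modification of type $\mu$ between trivial torsors extends to a map to $\overline H$. This is clear for $g_1\mu(E)g_2$, and it descends along flat covers.
\end{remark}

\begin{construction}\label{con:Y}
Let $\bar\Phi\in H(S_1[1/f])$ have type $\mu$ on $U_1$. Choose a non-empty sequence of blow-ups at closed points $Y\to\Spec S_1$ such that $\bar\Phi$ extends to $Y\to\overline H$ and the support of $\dv f$ has strict normal crossings. The reduced exceptional curve $\cC$ is proper and connected, and $H^1(Y,\cO)=0$. Put
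\[
D=\bar\Phi^*\Delta,\qquad Z=\dv f-D.
\]
The entries of $A=f\Ad\bar\Phi$ generate $\cO(-Z)$. So $Z$ is effective, and either $Z=0$, or $A$ vanishes at the closed point of $S_1$ and $Z$ has support $\cC$.

Blowing up $W/p^2$-valued points instead of closed points gives a flat lift $Y_2\to\Spec S_2$ of $Y$, which is an isomorphism over $U_2$. A \textbf{local lift} is a map $\Psi$ from an \'etale $Y_2$-scheme to $\overline H$ that lifts $\bar\Phi$. Local lifts exist on affine opens. By \eqref{eq:MC}, any two differ by a factor $1+p\Xi/f$ with $\Xi\in\fh\otimes\cO(-Z)$. On an affine cover these $\Xi$ form a cocycle, which is a coboundary in $\fh\otimes\cO$. Correcting by a bounding cochain and gluing, we obtain $\Phi^\flat\in H(S_2[1/E])$ such that
\begin{equation}\label{eq:flat}
\Phi^\flat=\Psi\cdot(1+p\,\Xi/f)\quad\text{with $\Xi$ regular, for every local lift $\Psi$.}
\end{equation}
\end{construction}

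\begin{proposition}[Rigidity modulo $p^2$]\label{prop:rigid}
Suppose that $p$ is odd and $e\geq2$. If $\Phi\in H(S_2[1/E])$ has type $\mu$ on $U_2$, then $\bar\Phi\in H(S_1)\mu(f)H(S_1)$.
\end{proposition}

\begin{proof}
Over $U_2$, the map $\Phi$ is itself a local lift. So it differs from $\Phi^\flat$ by $1+p\Xi/f$ with $\Xi$ regular on $U_1$, hence on $\Spec S_1$. It follows that \eqref{eq:flat} holds with $\Phi$ in place of $\Phi^\flat$.

\emph{Step 1: a regularity statement.} On an \'etale neighborhood of a closed point of $\cC$, write $\bar\Phi=g_1tg_2$. The functions $t_j$ and $\zeta=f/\theta(t)$ divide $f$, so they are units times monomials in the equations of the components of $\dv f$. Lift the units, the equations and $g_1,g_2$ to $Y_2$. We get a local lift $\Psi=\tilde g_1\tilde t\tilde g_2$ and a lift $\tilde f=\theta(\tilde t)\tilde\zeta$ of $f$, and $\tilde f\Ad\Psi$ is regular. Write
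\[
E=\tilde f+p\varepsilon,\qquad\Phi=\Psi\cdot(1+p\,\Xi/f).
\]
As $e\geq2$, the function $f$ vanishes at least twice along each component of $\cC$. At every closed point of $\cC$ in the neighborhood, $\tilde f$ and $E-p$ therefore lie in the square of the maximal ideal of $Y_2$, while $p$ does not. Hence $\varepsilon=1$ on $\cC$. The identity
\[
E\Ad\Phi=\tilde f\Ad\Psi+p\,\Ad\bar\Phi\circ(\varepsilon+\ad\Xi)
\]
now shows that
\begin{equation}\label{eq:regular}
\Ad\bar\Phi\circ(\varepsilon+\ad\Xi)\ \text{ is regular.}
\end{equation}

\emph{Step 2: the points of $\cC\cap D$.} Let $z$ be a closed point of $\cC\cap D$, and put $A^\circ=A/\zeta=\theta(t)\Ad\bar\Phi$. We claim that exactly one $t_j$ vanishes at $z$, that $\alpha_j$ has coefficient $1$ in $\theta$, and that
\begin{equation}\label{eq:image}
\operatorname{im}(1+\ad\Xi(z))=\ker A^\circ(z).
\end{equation}
After conjugating by $g_2$, we may ignore $g_1$ and $g_2$. Let $J\neq\emptyset$ be the set of $j$ with $t_j(z)=0$, and let $N$ be the set of negative roots involving some $\alpha_j$ with $j\in J$. Let $P_J$ be the parabolic subgroup whose roots are those outside $N$, and let $\fp\subset\hsc_k$ be the corresponding subalgebra. For $\beta\in N$, the function $\beta(t)^{-1}$ is regular and vanishes at $z$. By \eqref{eq:regular}, the image of $1+\ad\Xi(z)$ lies in $\fp$.

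Apply this to $h_\beta$ for $\beta\in N$. Since $p$ is odd, $\Xi(z)$ has no $e_\beta$-component, so $\Xi(z)\in\Lie P_J$. After conjugating by $P_J(k)$, it lies in the Lie algebra of the standard Borel subgroup; let $X_0$ be its toral component. Applying the inclusion to $e_\beta$ gives $d\beta(X_0)=-1$ for all $\beta\in N$. So no element of $N$ is a sum of two others. This forces $J=\{j\}$, with $\alpha_j$ of coefficient $1$ in $\theta$, and then $\ker A^\circ(z)=\fp$. As $N$ generates the root lattice, $X_0$ is the derivative of the $j$-th fundamental coweight. The eigenvalues of $1+\ad\Xi(z)$ on $\fp$ are thus $1$ and $2$, which gives \eqref{eq:image}.

\emph{Step 3: $Z=0$.} Suppose not, so that $Z$ has support $\cC$. Changing the local lift changes $\Xi$ by a section of $\fh\otimes\cO(-Z)$. So $\Xi|_\cC$ is a well-defined regular function on $\cC$, and hence a constant. By \eqref{eq:image}, the space $\fp_0=\ker A^\circ(z)$ is the same for all $z\in\cC\cap D$. This set is non-empty, since $D$ contains the strict transform of $V(f)$.

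Let $C$ be a component of $\cC$ not contained in $D$. By \eqref{eq:regular}, $\Ad\bar\Phi\circ(1+\ad\Xi)$ is regular on $C$, hence constant. So $\Ad\bar\Phi|_{\fp_0}$ is constant along $C$. The pointwise stabilizer of $\fp_0$ in $H_k$ is finite: for odd $p$, no non-zero element of $\fh_k$ commutes with all $h_\beta$ and with all $e_\beta$ for $\beta>0$. Hence $\bar\Phi$ is constant on $C$, and $C$ is disjoint from $D$. As $\cC$ is connected and meets $D$, there is no such $C$.

Thus $\cC\subset D$, and $A^\circ$ has constant kernel on $\cC$. The same argument applies to $\Phi^{-1}$, which has the same $D$ and $Z$. It shows that the conjugate by $g_1(z)$ of the parabolic opposite to $P_J$ is constant, so $A^\circ$ has constant image as well. The determinant of the isomorphism $\hsc_k/\fp_0\to\operatorname{im}A^\circ$ trivializes a positive power of $\cO(-Z)|_\cC$. The intersection form on $\cC$ is negative definite, so $Z=0$, a contradiction.

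\emph{Step 4.} Choose $z\in\cC$ on the strict transform of $V(f)$. Along that curve $\bar\Phi$ has type $\mu$, so the index $j$ of Step 2 is the one belonging to $\mu$. As $Z=0$, the rank of $A$ at the closed point of $S_1$ equals the rank of $A^\circ(z)$, which is $\dim\fn^-$. Now apply Lemma~\ref{lem:type}.
\end{proof}

\begin{proposition}\label{prop:exact}
In Construction~\ref{con:c}, suppose that $\Phi$ has type $\mu$, that $p$ is odd and that $e\geq2$. Let $B$ be the endomorphism $f\Ad\bar\Phi^{-1}$ of $\fh\otimes S_1$. Then $fc'=Bc$ in $\fh\otimes\mathsf I$.
\end{proposition}

\begin{proof}
It suffices to find $\Phi^\flat\in H(S_{n+1}[1/E])$ such that
\[
\Phi_x=\Phi^\flat(1+p^n\Xi_x/f),\qquad\Phi_y=\Phi^\flat(1+p^n\Xi_y/f),
\]
with $\Xi_x$ regular on $D(x)$ and $\Xi_y$ regular on $D(y)$. Indeed, \eqref{eq:cech} then gives $fc'-Bc=\Xi_y-\Xi_x$.

If $n=1$, then $\Phi_x$ and $\Phi_y$ are local lifts, and \eqref{eq:flat} provides $\Phi^\flat$. If $n\geq2$, Proposition~\ref{prop:rigid} shows that $\bar\Phi$ extends to $\Spec S_1\to\overline H$. The map $U_n\to\overline H$ given by $\Phi$ therefore lands in an affine open, and extends to $\Spec S_n$. Let $\Phi^\flat\colon\Spec S_{n+1}\to\overline H$ be any lift, and apply \eqref{eq:MC}.
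\end{proof}

\subsection{The triviality theorem}

\begin{theorem}\label{thm:trivial}
Let $\cG$ be an adjoint group over $\Z_p$, and $\lambda$ a cocharacter of $\cG_W$. Let $(P_n)$ be a compatible system of $\cG$-torsors on the $U_n$, with compatible modifications $\Phi\colon\varphi^*P_n\dashrightarrow P_n$. Write $\Phi_i$ for the component in $H_i$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\Phi_i$ has height at most $h$ for $i\in I_\lambda$ and height $0$ otherwise, and $eh<q(\cG,\lambda)$;
\item[(b)] $\lambda$ is minuscule, $\Phi$ has type $\lambda$, and $f\notin(x^p,y^p,(xy)^{p-1})$.
\end{enumerate}
Then the $P_n$ admit compatible trivializations.
\end{theorem}

\begin{proof}
We may assume that $\sigma$ is transitive on $I$. If $I_\lambda$ is empty, we are in case (a) with $h=0$, and we let $I'$ consist of any one index. Otherwise let $I'=I_\lambda$. In case (b), $p=2$ forces $e=1$, and $e=1$ falls under (a). So in case (b) we may assume that $p$ is odd and $e\geq2$.

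The torsor $P_1$ extends to $\Spec S_1$ by \cite[Th\'eor\`eme 6.13]{CTS}, so it is trivial. We show that every trivialization of $P_n$ lifts to $P_{n+1}$. Let $c=(c_i)_{i\in I}$ be its obstruction class. The class of the induced trivialization of $\varphi^*P_n$ is $c'=\varphi(c)$, so $c'_{\sigma i}=\varphi(c_i)$. For $i\notin I'$, Remark~\ref{rem:height0} gives
\begin{equation}\label{eq:compact}
c_i=\Ad(\bar\Phi_i)\,\varphi(c_{\sigma^{-1}i}),\qquad\bar\Phi_i\in H_i(S_1).
\end{equation}

Suppose that $c\neq0$. By \eqref{eq:compact}, the element $(c_i)_{i\in I'}$ is non-zero. It generates a module of finite length, so some multiple $(zc_i)_{i\in I'}$ with $z\in S_1$ is non-zero and killed by $\fm$. Choose $i\in I'$ with $zc_i\neq0$; then $zc_i$ is a non-zero constant vector times $[1/xy]$. Let $m\geq1$ be minimal with $j=\sigma^mi\in I'$, and put $Q=p^m$. Iterating \eqref{eq:compact}, we find
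\[
z^Qc'_j=X\otimes[1/(xy)^Q]\quad\text{with }X\in\fh_j\otimes S_1,\ X\not\equiv0\bmod\fm.
\]
On the other hand, $z^Qc_j$ is killed by $\fm$. Put
\[
\mathfrak a=\bigl((x^Q,y^Q):\fm\bigr)=(x^Q,y^Q,(xy)^{Q-1})\subset\fm^Q.
\]

In case (a), multiplying \eqref{eq:linear} by $z^Q$ shows that all entries of $f^h\Ad\bar\Phi_j\circ\ad X$ lie in $\mathfrak a$. Lemma~\ref{lem:norm}, for the $\fm$-adic valuation, gives $eh\geq Q$. This is impossible, since either $h=0$ or $Q\geq q(\cG,\lambda)$.

In case (b), Proposition~\ref{prop:exact} shows that $fz^Qc'_j$ is killed by $\fm$. So $f\in\mathfrak a\subset(x^p,y^p,(xy)^{p-1})$, which is again a contradiction.
\end{proof}

\section{Apertures and crystalline local systems}

\subsection{Purity for apertures}\label{sub:purity}

\begin{proof}[Proof of Theorem~\ref{thm:purity}]
\emph{Reductions.} As $R$ has depth $2$, every flat $R$-algebra $R'$ satisfies $H^0(U_R\otimes_RR',\cO)=R'$. The diagonal is affine by (F1), so restriction from $R'$ to $U_R\otimes_RR'$ is fully faithful. In particular, descent data extend. Artin stacks with affine diagonal satisfy fpqc descent \cite[Tag 0GRH]{Stacks}. Hence an object $\mathfrak Q$ over $U_R$ extends as soon as it does so after a faithfully flat extension of $R$.

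We may thus assume that $R$ is complete with algebraically closed residue field. Then $R=S/E$ as in Setup~\ref{setup:S}, and $e$ is the order of $p$ in $R$. The scheme $U_R$ is connected, and simply connected by Zariski--Nagata purity. By (F1), if the adjoint quotient of $\mathfrak Q$ extends over $R$, then its lift $\mathfrak Q$ extends uniquely at each finite level. So we may assume that $\cG$ is adjoint.

\emph{The torsor on $U_n$.} The object $\mathfrak Q$ includes a local system on $\Spec R[1/p]$. By (F4), this gives compatible $\cG$-torsors with Frobenius over the rings $S_n[1/E]$. For $s\in\{x,y,xy\}$, let $A_s$ be the $(p,E)$-adic completion of $S[1/s]$. By (F3), $\mathfrak Q$ gives compatible windows over the $A_s$. By (F4), the two kinds of data agree over $(A_s/p^n)[1/E]$. Beauville--Laszlo gluing produces torsors $P_n$ on $U_n$, with modifications $\Phi\colon\varphi^*P_n\dashrightarrow P_n$ of type $\mu$.

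By Theorem~\ref{thm:trivial}, the $P_n$ are compatibly trivial. The matrices $E\Ad\Phi^{\pm1}$ then have entries in $\varprojlim S_n=S$, so $\Phi\in\cG(S[1/E])$.

\emph{The window over $S$.} We claim that $\Phi\in\cG(S)\mu(E)\cG(S)$. We check this in each factor $H=H_i$, and may assume that $\mu$ is non-trivial there. At least one of $A_x$ and $A_y$ is non-zero, so $\Phi$ has type $\mu$ at the generic point of $V(E)$.

Setting $x=y=0$ gives $\Phi_0\in H(W[1/p])$ with $p\Ad\Phi_0$ integral. So its Cartan invariant $\nu$ is minuscule or zero. Choose an extension $\tilde H$ of $H$ by a split central torus, with simply connected derived group. As $\operatorname{Pic}S[1/E]=0$, we can lift $\Phi$ to $\tilde H(S[1/E])$. Every character of $\tilde H$ sends this lift into $E^{\Z}S^\times$, where the order along $E$ equals the $p$-adic order at $x=y=0$. So $\nu$ and $\mu$ have the same class in $\pi_1(H)$. Each class contains only one dominant coweight that is minuscule or zero, so $\nu=\mu$. Lemma~\ref{lem:type} now proves the claim.

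\emph{Descent.} Let $S_\infty$ be the $(p,E)$-completed perfection of $S$. The ring $R_\infty=S_\infty/E$ is perfectoid and faithfully flat over $R$. By (F3), the window $\Phi$ defines an aperture $\mathfrak Q_\infty$ over $R_\infty$. It has the same local system on $R_\infty[1/p]$ as $\mathfrak Q$, and the same windows over the perfections of the $A_s$. These identifications are compatible, because they are the ones used to glue the $P_n$. So $\mathfrak Q_\infty$ extends the pullback of $\mathfrak Q$ to $U_R\otimes_RR_\infty$, and $\mathfrak Q$ extends by the first paragraph.
\end{proof}

\subsection{Crystalline local systems of arbitrary type}\label{sub:cris}

Let $k$ be algebraically closed, and put $\Sig=W[[u,t_1,\dots,t_n]]$, with $\varphi$ raising the variables to their $p$-th powers. Put $U^{\mathrm{an}}=\Spec\Sig\smallsetminus V(p,u)$.

\begin{lemma}\label{lem:structure}
Let $\cH$ be reductive over $W$, and $P$ an $\cH$-torsor on $U^{\mathrm{an}}$. Then $P$ is trivial if its pushout to $\cH^{\ad}$ is trivial, or if its pushout along a closed immersion $\cH\subset\cH'$ of reductive groups is trivial.
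\end{lemma}

\begin{proof}
In the first case $P$ reduces to the center, hence to a split maximal torus, and $\operatorname{Pic}U^{\mathrm{an}}=0$. In the second case $P$ is given by a map from $U^{\mathrm{an}}$ to the affine scheme $\cH'/\cH$. This map extends to the strictly henselian scheme $\Spec\Sig$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cris}]
By (F5) and flat base change, we may assume that the residue field is algebraically closed and that the base is $\cO_L[[t_1,\dots,t_n]]=\Sig/E(u)$. Here $E$ is a unit multiple of an Eisenstein polynomial, with $E(0)=p$. We have a $\cG$-torsor $P$ on $U^{\mathrm{an}}$ with Frobenius $\Phi$, and must show that $P$ is trivial. By Lemma~\ref{lem:structure}, we may assume that $\cG$ is adjoint.

Along $V(E)$, the relative position of $\Phi$ is $\lambda$, up to the sign convention. Indeed, the maps $t_j\mapsto[a_j]u$ with $a\in k^n$ commute with $\varphi$ and give a Zariski dense set of $\cO_L$-points. At these points the assertion is Kisin's description of the Hodge filtration \cite[\S1.2]{Kis}. So the poles of the $\Ad\Phi_i$ are bounded as in Theorem~\ref{thm:trivial}(a), with $h=\max_\alpha\langle\alpha,\lambda\rangle$.

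Let $\cE$ be the reflexive hull of the bundle attached to $P$ and a faithful representation. Its non-free locus $Z\subset V(p,u)$ has codimension at least $3$ in $\Spec\Sig$. As the quotient of the general linear group by $\cG$ is affine, $P$ extends to the complement of $Z$.

Suppose that $Z\neq\emptyset$. Choose a non-zero element of $k[[t_1,\dots,t_n]]$ vanishing on $Z$, and $a\in k^n$ at which its initial form does not vanish. The surjection $\Sig\to S=W[[u,t]]$ with $t_j\mapsto[a_j]t$ commutes with $\varphi$, and $\Spec S$ meets $Z$ only in the closed point. By Theorem~\ref{thm:trivial}(a), $\cE$ is compatibly trivial on the $U_m$. Let $U$ be the punctured spectrum of $S$. The module $H^1(U,\cE)$ has finite length \cite[VIII.2.3]{SGA2}, so $H^0(U,\cE)=\varprojlim H^0(U_m,\cE)$, which is free. Thus $\cE$ is trivial on $U$.

Finally we climb from $S$ to $\Sig$, one regular parameter at a time. Let $\Lambda\to\Lambda/s$ be one step, and suppose that $\cE$ is trivial on $V'=\Spec(\Lambda/s)\smallsetminus Z$. Put $V=\Spec\Lambda\smallsetminus Z$. By counting dimensions, $Z$ has codimension at least $3$ in both spectra. So $H^1(V',\cE)=0$, and $H^1(V,\cE)$ is finitely generated by \emph{loc.\ cit.} Multiplication by $s$ is surjective on the latter module, which therefore vanishes. Hence $H^0(V,\cE)/s=H^0(V',\cE)$ is free, and so is $H^0(V,\cE)$. At the last step we find that $\cE$ is free, contrary to $Z\neq\emptyset$.
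\end{proof}

\section{Maps to integral canonical models}\label{sec:global}

\subsection{The local case}

\begin{proposition}\label{prop:local}
Let $R$ be a complete $q$-mild $\cO$-algebra of dimension $d\geq2$, with algebraically closed residue field $k$. Then every map $\psi\colon U_R\to\Ss_K$ from its punctured spectrum extends to $\Spec R$.
\end{proposition}

\begin{proof}
For $d=2$, combine Theorem~\ref{thm:purity} with (F2).

In general $R$ has a $q$-mild regular quotient of dimension $2$. In case (a) of Definition~\ref{def:mild}, restrict $f$ to a plane on which its initial form is non-zero. Case (b) is in \cite{GV}, and we recall a proof. The forms of degree $m\leq2p-3$ whose restriction to every plane lies in $(x^p,y^p)$ make up a torus-stable space, which is therefore spanned by monomials. A monomial with all exponents less than $p$ is not in this space. To see this, substitute $x$ for its first variables, $x+y$ for the next, and $y$ for the rest, in such a way that $x^by^{m-b}$ occurs for $b=\min(m,p-1)$.

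It remains to show the following: if $R$ is complete and regular of dimension at least $3$, if $s$ is a regular parameter, and if $\psi$ extends over $R/s$, then $\psi$ extends over $R$. The map $\Spec R/s\to\Ss_K$ lifts to an affine \'etale chart $\Spec B\to\Ss_K$. By \'etaleness, this determines compatible lifts $U_{R/s^n}\to\Spec B$ of $\psi$. As $R/s^n$ has depth at least $2$, we get maps $B\to R/s^n$, and in the limit a map $\psi'\colon\Spec R\to\Ss_K$. The equalizer of $\psi$ and $\psi'$ is a closed subscheme of the integral scheme $U_R$ containing all the $U_{R/s^n}$. By Krull's intersection theorem, it is $U_R$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the definition of an ICM, (1) implies (2) and (3).

Let $\Gamma\subset\cX\times_\cO\Ss_K$ be the schematic closure of the graph of $\psi$. Then $\psi$ extends if and only if $\Gamma\to\cX$ is an isomorphism, and the formation of $\Gamma$ commutes with flat base change. Let $\cX^\circ$ be the largest open over which $\psi$ extends. A point $x$ lies in $\cX^\circ$ as soon as $\psi$ extends over a faithfully flat $\cO_{\cX,x}$-algebra.

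Assume (2). By the pointwise criterion for ICMs, $\cX^\circ$ contains all points of codimension at most $1$. Suppose that $x$ is a generic point of $\cX\smallsetminus\cX^\circ$. Let $R$ be obtained from $\widehat\cO_{\cX,x}$ by extending a Cohen ring to the Witt vectors of an algebraic closure of the residue field. It is $q$-mild, and $U_R$ maps to $\cX^\circ$. Proposition~\ref{prop:local} gives $x\in\cX^\circ$, a contradiction. So (1) holds.

Assume (3). By flatness, every closed point of the special fiber lifts to some $\cX(\cO_F)$, and so lies in the image of $\Gamma$. This image is constructible, so it contains each generic point $\xi$ of the special fiber. Over the discrete valuation ring $\cO_{\cX,\xi}$, the space $\Gamma$ is then faithfully flat, separated, and generically an isomorphism. Its diagonal is a schematically dense closed immersion, so it is a faithfully flat monomorphism, and hence an isomorphism. Thus $\xi\in\cX^\circ$, which gives (2).
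\end{proof}

\section{Optimality of the threshold}\label{sec:sharp}

Throughout this section, $\mu$ is a minuscule cocharacter of a reductive group $\cG$, and the minimum defining $q=q(\cG,\mu)=p^g$ is attained on a factor that is not of rank one. We take $k=\overline{\mathbb F}_p$.

\subsection{An orbit of orthogonal roots}

\begin{lemma}\label{lem:roots}
There are a maximal torus $\cT\subset\cG$ over $\Z_p$, a conjugate of $\mu$ in $X_*(\cT_W)$, and a Frobenius orbit $(\beta_i=\sigma^i\beta_0)_{i\in\Z/r}$ of pairwise orthogonal long roots with $r>g$, such that the integers $m_i=\langle\beta_i,\mu\rangle$ satisfy
\[
m_0=-1,\qquad m_1=\dots=m_{g-1}=0,\qquad m_g=1.
\]
\end{lemma}

\begin{proof}
Start with a maximal torus in a Borel subgroup over $\Z_p$, and choose $i,\sigma^gi\in I_\mu$ in the given factor. If $\sigma^gi\neq i$, let $\beta_0$ be the highest root of $H_i$. Take $\mu$ antidominant in $H_i$ and dominant in $H_{\sigma^gi}$.

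Otherwise $i$ is the only element of $I_\mu$ in its orbit, and $\tau=\sigma^g$ acts on the roots of $H_i$. Since rank one is excluded, the list of minuscule coweights provides orthogonal long roots $\beta,\beta'$ with $\langle\beta,\mu\rangle=-1$ and $\langle\beta',\mu\rangle=1$. By Lang's theorem we may twist the torus so that $\tau$ becomes any element of its coset modulo the Weyl group. We need an element of this coset that sends $\beta$ to $\beta'$, and under which the orbit of $\beta$ is orthogonal.

The two roots lie in a subsystem of type $A_3$ or $B_2$, so the Weyl group contains an element exchanging them. Outside type $D_4$, each outer automorphism has a representative fixing both. In types $A$ and $E_6$ take $-s_\beta s_{\beta'}$; in type $D_n$ with $n\geq5$, change the sign of a coordinate occurring in neither root. So the coset contains an element exchanging $\beta$ and $\beta'$.

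In type $D_4$, complete $\beta,\beta'$ to four orthogonal roots. Their permutation group $S_4$ acts on the root system and maps onto the outer automorphism group. The kernel is the Klein group, which is transitive. So each coset contains a permutation sending $\beta$ to $\beta'$.
\end{proof}

\subsection{A crystalline local system without an aperture}

\begin{setup}
Let $L/W[1/p]$ be an extension of degree $e\geq q$, and let $E\in W[u]$ be the Eisenstein polynomial of a uniformizer. Put $S=W[[u,t]]$ and $R=S/E=\cO_L[[t]]$. Let $\Pi$ be the fundamental group of $\Spec R[1/p]$, based over $t=0$.

Orthogonal long roots give commuting copies of $\SL_2$. Lemma~\ref{lem:roots} therefore gives a homomorphism with central kernel
\[
\cH=(\Res_{\Z_{p^r}/\Z_p}\SL_2)\rtimes\cT\longrightarrow\cG.
\]
The reductive group $\cH$ embeds in $(\Res_{\Z_{p^r}/\Z_p}\GL_2)\times\cT$ by $(s,\tau)\mapsto(s\cdot\mathrm{diag}(\beta_0(\tau),1),\tau)$. Let $\rho_0\colon\Pi\to\cT(\Z_p)$ be the \'etale realization of a Lubin--Tate $(\cT,\mu)$-aperture over $W$ \cite[Remarks 3.1.7, 3.1.8]{MY}, and put $\chi=\beta_0\circ\rho_0$.
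\end{setup}

\begin{proposition}\label{prop:example}
There are crystalline representations $\rho,\rho'\colon\Pi\to\cG(\Z_p)$ of type $\mu$, conjugate under an element of $\SL_2(\Q_{p^r})$, such that $\rho$ comes from an aperture over $R$ and $\rho'$ does not.
\end{proposition}

\begin{proof}
Let $M$ be the free $S$-module on symbols $a_i,b_i$ for $i\in\Z/r$. Let $\Z_{p^r}$ act on $a_i$ and $b_i$ through $\sigma^i$, and put
\[
\Phi(a_{i-1})=E^{m_i}a_i,\qquad\Phi(b_{i-1})=b_i+\xi_ia_i,
\]
where $\xi_0=-tu^{e-1}/E$, $\xi_g=u^{e-q}t^q$, and the other $\xi_i$ vanish. Multiply $\Phi$ by $E$ at the indices with $m_i=-1$. This twist turns $M$ into a Breuil--Kisin module whose Frobenius is integral with cokernel killed by $E$, and the twisting module is of the same kind. Such modules are equivalent to prismatic Dieudonn\'e crystals over $R$; see \cite[\S5.2]{ALB} and \cite[Theorem 1.1.1]{Ito}. So $M$ is the value of a prismatic $F$-crystal.

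Its \'etale realization is an extension
\[
0\to\Z_{p^r}(\chi)\to\mathsf T\to\Z_{p^r}\to0.
\]
Here the character is $\chi$ because, $k$ being algebraically closed, a Breuil--Kisin module of rank one over $\Z_{p^r}\otimes W[[u]]$ is determined by the exponents $m_i$. At $t=0$ the $b_i$ split the extension. Let $b\in\mathsf T$ be the resulting lift of $1$, and let $\delta\colon\Pi\to\Z_{p^r}(\chi)$ be its cocycle.

\emph{The cocycle $\delta$ is divisible by $p$.} Put $\eta_i=(t/u)^{p^i}$ for $0\leq i<g$, and $\eta_i=0$ otherwise. Since $E\equiv u^e\bmod p$, we have $\xi_i\equiv E^{m_i}\eta_{i-1}^p-\eta_i$. So the elements $w_i=b_i-\eta_ia_i$ of $(M/p)[1/u]$ satisfy $\Phi(w_{i-1})=w_i$. Their sum is a section of $\mathsf T/p$ over $R_\infty[1/p]$, with $R_\infty$ as in \S\ref{sub:purity}, and it specializes to $b$ at $t=0$.

By \cite[Proposition 5.4.53]{GRa}, this section is defined over $R'=R[u^{1/p^n},t^{1/p^n}][1/p]$ for some $n$. Let $Y$ be the connected component of the finite \'etale scheme $\mathsf T/p$ that contains it. Then $\Spec R'\to Y$ is surjective, and $\Spec R'$ has a single point over $t=0$. So the fiber of $Y$ at $t=0$ is the $L$-rational point $b$, and $Y$ has degree one. Thus $b$ is $\Pi$-invariant modulo $p$, as claimed.

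We can now define $\rho,\rho'\colon\Pi\to\cH(\Z_p)$ by
\[
\rho=\left(\begin{pmatrix}1&p\delta\\0&1\end{pmatrix},\rho_0\right),\qquad
\rho'=\left(\begin{pmatrix}1&\delta/p\\0&1\end{pmatrix},\rho_0\right).
\]
They are conjugate under $\mathrm{diag}(p,p^{-1})$. They are crystalline in a faithful representation, and have type $\mu$ because they do at $t=0$. The rank two representation underlying $\rho$ comes from the free module on the $a_i$ and $pb_i$. By Lemma~\ref{lem:structure}, the $\cH$-torsor of $\rho$ on $U^{\mathrm{an}}$ is trivial. By (F5), the pushout of $\rho$ to $\cG$ comes from an aperture.

Suppose that the same holds for $\rho'$. Apply Lemma~\ref{lem:structure} to the image of $\cH$ in $\cG$, and then to $\cH$. It shows that the lattice $p\mathsf T+\Z_{p^r}b$ underlying $\rho'$ comes from a free module $M'$. We have $pM\subset M'\subset M$, and the image of $M'$ spans $\langle w_i\rangle$ in $(M/p)[1/u]$. So $M'$ agrees in codimension one with
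\[
M''=\ker\bigl(M\to(M/p)[1/u]/\langle w_i\rangle\bigr).
\]
Since $M'$ is free and contained in the torsion free module $M''$, the two are equal. But the component of $M''$ of index $0$ is $\{(s_1,s_2)\in S^2:us_1+ts_2\in pS\}$. This is the module of relations among $p,u,t$, which is not free.
\end{proof}

\subsection{Passage to the Shimura variety}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
At every point of the special fiber of a smooth $\cO_F$-scheme, $p$ has order $e$. So Theorem~\ref{thm:main} gives $(\ast)$ when $e<q$.

Suppose that $e\geq q$. Apply Proposition~\ref{prop:example} to $(\cG^c,-\mu_v)$, with $L$ the completed maximal unramified extension of $F$. Write $\rho'=\gamma^{-1}\rho\gamma$. As $\SL_2$ is simply connected, $\gamma$ lifts to $G(\Q_p)$.

By hypothesis, the special fiber of the aperture of $\rho$ comes from a point of $\Ss_K(k)$. As $\varpi$ is formally \'etale, this point lifts to $\psi_0\colon\Spec R\to\Ss_K$ with $\psi_0^*\Et\simeq\rho$. The image of $\rho$ lies in $\cG^c(\Z_p)\cap\gamma\cG^c(\Z_p)\gamma^{-1}$. So the generic fiber of $\psi_0$ lifts to the Hecke correspondence $\Sh_{K\cap\gamma K\gamma^{-1}}$. Composing with the other projection gives $\psi\colon\Spec R[1/p]\to\Sh_K$ with $\psi^*\Et\simeq\rho'$. Since $\rho'$ comes from no aperture, $\psi$ does not extend to $\Spec R$.

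The map $\cO_F\to R$ is regular, so $R$ is a filtered colimit of smooth $\cO_F$-algebras \cite[Tag 07GC]{Stacks}. The map $\psi_0$ and its lift to the correspondence descend to one of these algebras, say $B$. We obtain $\psi_B\colon\Spec B[1/p]\to\Sh_K$. At each integral point of $\Spec B$, the representation $\psi_B^*\Et$ is rationally conjugate to a crystalline one, so $\psi_B$ is pointwise crystalline. It does not extend to $\Spec B$, because $\psi$ does not extend to $\Spec R$.
\end{proof}

\begin{thebibliography}{DLMS}
\bibitem[ALB]{ALB} J. Ansch\"utz and A.-C. Le Bras, \emph{Prismatic Dieudonn\'e theory}, Forum Math. Pi \textbf{11} (2023).
\bibitem[BST]{BST} B. Bakker, A. Shankar and J. Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.
\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Prismatic $F$-crystals and crystalline Galois representations}, Camb. J. Math. \textbf{11} (2023).
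\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979).
\bibitem[DCP]{DCP} C. De Concini and C. Procesi, \emph{Complete symmetric varieties}, in: Invariant theory, Lecture Notes in Math. \textbf{996}, Springer, 1983.
\bibitem[DLMS]{DLMS} H. Du, T. Liu, Y. S. Moon and K. Shimizu, \emph{Completed prismatic $F$-crystals and crystalline $\Z_p$-local systems}, Compos. Math. \textbf{160} (2024).
\bibitem[GRa]{GRa} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. \textbf{1800}, Springer, 2003.
\bibitem[GV]{GV} O. Gabber and A. Vasiu, \emph{Purity for Barsotti--Tate groups in some mixed characteristic situations}, Algebr. Geom. \textbf{8} (2021); arXiv:1809.05141.
\bibitem[GM]{GM} Z. Gardner and K. Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, preprint, 2024.
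\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, Documents Math\'ematiques \textbf{4}, Soc. Math. France, 2005.
\bibitem[GR]{GR} H. Guo and E. Reinecke, \emph{A prismatic approach to crystalline local systems}, Invent. Math. \textbf{236} (2024).
\bibitem[Ito]{Ito} K. Ito, \emph{Prismatic $G$-displays and descent theory}, arXiv:2303.15814.
\bibitem[Kis]{Kis} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in: Algebraic geometry and number theory, Progr. Math. \textbf{253}, Birkh\"auser, 2006.
\bibitem[Li]{Li} S. Li, \emph{An equivariant compactification for adjoint reductive group schemes}, preprint, 2023.
\bibitem[LM]{LM} T. Liu and Y. S. Moon, \emph{Relative crystalline representations and $p$-divisible groups in the small ramification case}, Algebra Number Theory \textbf{14} (2020).
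\bibitem[MY]{MY} K. Madapusi and A. Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.
\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem[Str]{Str} E. Strickland, \emph{A vanishing theorem for group compactifications}, Math. Ann. \textbf{277} (1987).
\bibitem[VZ]{VZ} A. Vasiu and T. Zink, \emph{Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. \textbf{15} (2010); arXiv:0909.0969.
\end{thebibliography}

\end{document}
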